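# Multicommodity multicast without planarity: a short proof of an O(log³ k) approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iglesias, Rajaraman, Ravi and Sundaram gave an $O(\log^3 k\cdot\log n/\log\log n)$-approximation for minimum-time multicommodity multicast with $k$ pairs in an $n$-vertex planar graph. We give a short, self-contained proof of a stronger statement: there is a deterministic $O(\log^3 k)$-approximation in every undirected graph. The proof uses no separators and no linear programming. Its only black boxes are breadth-first search and bipartite matching.

## 1. Introduction

Let $G$ be an undirected graph on $n$ vertices. A *schedule* is a sequence of matchings of $G$, one per round, and its *length* is the number of rounds. In each round, the two ends of every matched edge exchange everything they know.

In *multicommodity multicast* we are given pairs $(s_1,t_1),\dots,(s_k,t_k)$. We seek a shortest schedule that delivers the message of $s_i$ to $t_i$ for every $i$, and we write OPT for its length. The ends of the pairs are called *terminals*. We assume that $k\ge2$ and that each pair consists of two distinct vertices in the same component.

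### Previous results

For a single source, Ravi [10] gave the first polylogarithmic approximation. Bar-Noy, Guha, Naor and Schieber [1] obtained the ratio $O(\log k)$, and Elkin and Kortsarz [3] obtained $O(\log k/\log\log k)$.

Nikzad and Ravi [8] introduced the multicommodity problem and obtained the ratio $2^{\tilde O(\sqrt{\log k})}$ in general graphs. The main theorem of Iglesias, Rajaraman, Ravi and Sundaram [5, Theorem 1.1] gives the ratio
$$O\!\left(\log^3k\cdot\frac{\log n}{\log\log n}\right)$$
in polynomial time in planar graphs. They also extend it to graphs excluding a fixed minor. Their proof combines:

- recursive shortest-path separators;
- a linear program whose solution is rescaled through the recursion;
- a rounding algorithm based on the Lovász–Cherkassky multiflow theorem and a rounding theorem of Karp et al.;
- Ravi's conversion of trees of small degree and diameter into schedules.

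I know of no later improvement or simplification of either multicommodity result. Kamali and Seyed-Javadi [6] recently used separators and a linear program to obtain $O(\log^2k)$ for a different problem, single-source multicast in planar digraphs.

### What is new

**Theorem 1.** *There is a deterministic polynomial-time algorithm that, given any undirected graph and $k$ pairs, constructs a multicommodity multicast schedule of length $O(\mathrm{OPT}\cdot\log^3k)$.*

Theorem 1 contains the main theorem of [5] and its minor-free extension, and it removes the factor $\log n/\log\log n$. To my knowledge it is the first polylogarithmic approximation for general graphs. Its complete proof is in Sections 2–4 and uses none of the four ingredients above. Section 5 gives two short complements that the proof does not need, one of which is the ratio $O(\log^2 k)$ for planar graphs.

**The idea.** Place $\Theta(\log k)$ tokens at every terminal and let them spread like messages. If $s$ and $t$ ever hold the same token, then running the schedule backwards and then forwards takes the message of $s$ to $t$. Otherwise their token sets are disjoint, so together they hold twice the number that we require of each. This slack lets us discard a constant fraction of all tokens and then refill both ends, for all pairs at once, with $O(\log k)$ ordinary multicasts. After $O(\log k)$ such phases, too few tokens remain for any pair to hold disjoint sets.

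**Credit.** The new step is this token argument. Lemma 2 is a multi-source form of the known $O(\log k)$ multicast bound. Its packing-and-matching proof follows the approach of [3, 8], and I claim no novelty for it. Lemma 3 is a routine use of the method of conditional expectations [9]. Reversing a schedule is a standard device in gossip algorithms [2, 4]. Passing a shrinking sample between the two ends of a pair is reminiscent of Thorup–Zwick distance oracles [12].

## 2. Notation

Write $SS'$ for the schedule $S$ followed by $S'$, and $\overline S$ for $S$ with its rounds in reverse order. Write $u\to_S v$, and say that $v$ *hears from* $u$, if a message starting at $u$ is known to $v$ after $S$. Equivalently, there is a walk from $u$ to $v$, possibly with no edges, whose edges are used in strictly increasing rounds. Two facts follow at once:

- if $u\to_S v$ and $v\to_{S'}w$, then $u\to_{SS'}w$;
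- $u\to_S v$ if and only if $v\to_{\overline S}u$.

We use only one property of the optimum. Let $H^*$ be the union of the matchings of an optimal schedule. Then

> $(\ast)$ $H^*$ has maximum degree at most OPT, and it joins every pair by a path of length at most OPT.

## 3. Two lemmas

**Lemma 2 (multicast from a set).** *There is a polynomial-time procedure with the following properties. Its input is $G$, an integer $L\ge1$, and vertex sets $R,T$ with $|T|<2^m$. It either fails or returns a schedule of length at most $4Lm$ in which every vertex of $T$ hears from some vertex of $R$. It does not fail if $G$ has a subgraph $H$ of maximum degree at most $L$ in which every vertex of $T$ is within distance $L$ of $R$.*

The procedure is not given $H$. In all our uses $L$ is polynomially bounded.

*Proof.* We use induction on the integer $m$. If $T$ is empty, as it is when $m=0$, return the empty schedule.

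Otherwise, greedily choose a maximal family of vertex-disjoint paths in $G$, each of length at most $2L$ and each joining two distinct vertices of $T$. Let $T'$ contain one end of each path, so $|T'|<2^{m-1}$. Let $W$ consist of $R$ and all vertices of these paths.

For $t\in T\setminus W$, let $B_t$ be the ball of radius $L$ around $t$ in $G-W$. These balls are pairwise disjoint, since two intersecting balls would give another path for the family.

Assign to each ball $B_t$ an edge $u_tw_t$ with $u_t\in B_t$ and $w_t\in W$, using each vertex of $W$ at most $L$ times. This is a bipartite matching problem between the balls and $L$ copies of each vertex of $W$. Fail if it has no solution.

If $H$ exists, there is a solution. Follow a shortest path in $H$ from $t$ to $R$, and let $u_tw_t$ be the edge on which it first enters $W$. Then $u_t\in B_t$. Since the balls are disjoint, these are distinct edges of $H$, so at most $L$ of them meet any vertex of $W$. The same $H$ also serves for the recursive call on $T'\subseteq T$.

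Call a vertex *informed* once it has heard from $R$. The schedule has four parts.

1. Inform $T'$ recursively, in at most $4L(m-1)$ rounds. Fail if this call fails.
2. In $2L$ rounds, relay from $T'$ along all the disjoint paths. Now all of $W$ is informed.
3. In $L$ rounds, let each $w\in W$ call its assigned vertices $u_t$ one at a time. The $u_t$ are distinct and lie outside $W$, so each round is a matching.
4. In $L$ rounds, relay from each $u_t$ to $t$ inside the disjoint balls $B_t$.

This informs $T$ in at most $4Lm$ rounds. ∎

**Lemma 3 (colouring).** *Let $m\ge1$. Given at most $2^m$ subsets $F_i$ of a finite set $A$, each of size $4m$, one can in polynomial time colour $A$ with $128m$ colours so that every $F_i$ contains at least $3m$ different colours.*

*Proof.* Colour the elements one at a time. Let $u_i$ be the number of uncoloured elements of $F_i$. Let $r_i$ be the number of elements of $F_i$ that received a colour already present in $F_i$. Put
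$$\Phi=\sum_i 2^{u_i}\,32^{r_i}.$$
Initially $\Phi\le 2^m2^{4m}=32^m$.

Suppose the next element gets a uniformly random colour. If it is not in $F_i$, the $i$th term is unchanged. If it is in $F_i$, then $u_i$ drops by one, and $r_i$ rises by one with probability at most $4m/128m=1/32$. In expectation, the term is then multiplied by at most $\frac12\left(1+\frac{31}{32}\right)<1$. So some colour does not increase $\Phi$, and we find one by trying them all.

At the end, $32^{r_i}\le\Phi\le32^m$. Hence $F_i$ contains $4m-r_i\ge3m$ colours. ∎

## 4. Proof of Theorem 1

Let $m$ be the least integer with $2^m>2k$. Then $m=O(\log k)$, and there are fewer than $2^m$ terminals. We run the algorithm below for $L=1,2,\dots$, abandon a run as soon as Lemma 2 fails, and return the output of the first completed run.

Create $2m$ distinct *tokens* at each terminal, and call that terminal their *home*. The algorithm builds a schedule $S$ by appending rounds. A vertex *holds* a token if it hears from the token's home under the current $S$. A pair is *linked* if its two ends hold a common token. Appending rounds preserves both holding and being linked. Each token is also marked *live* or *discarded*; this mark is only for bookkeeping.

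> **Algorithm.** Start with $S$ empty and all tokens live. While some pair is unlinked, perform the following phase.
>
> 1. For each unlinked pair $(s_i,t_i)$, choose a set $F_i$ of $4m$ live tokens, each held by $s_i$ or by $t_i$. By Lemma 3, colour the live tokens afresh with $128m$ colours so that each $F_i$ contains at least $3m$ colours.
> 2. Discard the $m$ largest colour classes.
> 3. For each remaining colour $c$ in turn, let $R$ be the set of vertices holding a live token of colour $c$. Let $T$ consist of both ends of every pair that has an end in $R$. Apply Lemma 2 to $R$ and $T$, and append the resulting schedule to $S$.
>
> When all pairs are linked, output $\overline S S$.

**Step 1 is always possible.** We prove the following invariant:

> At the start and end of every phase, each end of every unlinked pair holds at least $2m$ live tokens.

This holds initially. Suppose it holds at the start of a phase, and let $(s_i,t_i)$ be unlinked. Its ends hold disjoint sets of tokens, so together they hold at least $4m$ live tokens. Thus $F_i$ exists.

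At least $3m-m=2m$ of the colours in $F_i$ survive Step 2. For each such colour $c$, one of $s_i,t_i$ lies in $R$ in Step 3, so both lie in $T$. Both therefore hold a live token of colour $c$ afterwards. Tokens of different colours are distinct, so the invariant holds at the end of the phase.

**There are at most $128m$ phases.** Initially fewer than $2m\cdot2^m$ tokens are live. Each phase discards at least a $1/128$ fraction of the live tokens. After $128m$ phases, their number would be less than
$$2m\cdot2^m\left(1-\tfrac1{128}\right)^{128m}\le 2m\,(2/e)^m<2m .$$
By the invariant, no pair can then be unlinked.

**The output is feasible.** At the end, $s_i$ and $t_i$ hold a common token. Let $a$ be its home. Then $s_i\to_{\overline S}a$ and $a\to_S t_i$, so $s_i\to_{\overline SS}t_i$.

**The run with $L=\mathrm{OPT}$ does not fail.** In Step 3, every vertex of $T$ either lies in $R$ or is paired with a vertex of $R$. By $(\ast)$, the subgraph $H^*$ satisfies the condition of Lemma 2.

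**Length and running time.** The first completed run therefore has $L\le\mathrm{OPT}$. It has at most $128m$ phases, and each phase appends fewer than $128m$ schedules of length at most $4Lm$. So the output has length
$$O(Lm^3)=O(\mathrm{OPT}\cdot\log^3k).$$
Serving the pairs one at a time shows that $\mathrm{OPT}\le kn$, so there are at most $kn$ runs. Each run takes polynomial time, since there are only $O(k\log k)$ tokens and their holders can be found by simulating $S$. ∎

## 5. Two complements

Theorem 1 is now proved. This section records two further uses of Lemma 2.

### 5.1 Planarity saves one more logarithm

We use the following form of the Lipton–Tarjan separator theorem [7], stated by Thorup [11, Lemma 2.3]. *Given a connected planar graph with nonnegative vertex weights and a rooted spanning tree, one can find in polynomial time three tree paths starting at the root such that, after their vertices are deleted, every component has at most half the total weight.*

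**Theorem 4.** *In planar graphs, a schedule of length $O(\mathrm{OPT}\cdot\log^2k)$ can be found deterministically in polynomial time.*

*Proof.* Define $m$ and search for $L$ as in Section 4.

*The paths.* Give terminals weight 1 and all other vertices weight 0. Repeat the following $m$ times. In every remaining component, apply the separator theorem to a breadth-first tree, obtaining $P_1,P_2,P_3$. Delete $P_1$, then $P_2\setminus P_1$, then $P_3\setminus(P_1\cup P_2)$, in three steps. Each of these sets is empty or a subpath of a shortest path.

Let $X_j$ be the set of vertices deleted in the first $j$ steps. Then $X_0=\emptyset$, the set $X_{3m}$ contains every terminal, and the deleted paths are vertex-disjoint. Moreover, $X_j$ meets each component of $G-X_{j-1}$ in a single shortest path of that component, or not at all.

*The schedule.* Put $\sigma=12Lm^2$ and $d=2\sigma+L$. Let $Z$ be the schedule that alternates between the odd and even edges of all deleted paths for $d+1$ rounds. Then $a\to_Z b$ whenever $a$ and $b$ are at most $d$ apart on one of these paths.

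Start with $S$ empty. Call a pair $(s,t)$ *open* if $\overline SZS$ does not deliver the message of $s$ to $t$. Appending rounds to $S$ never makes a pair open. For $j=3m,\dots,1$:

- let $R$ be the set of vertices that hear from $X_{j-1}$ under $S$;
- let $T$ be the set of ends of open pairs;
- append to $S$ the schedule given by Lemma 2 for $R$ and $T$.

The length of $S$ never exceeds $3m\cdot 4Lm=\sigma$.

Before iteration $j$, both ends of every open pair hear from $X_j$. This holds for $j=3m$, and iteration $j$ establishes it for $j-1$. Since $X_0$ is empty, a completed run leaves no open pair. We output $\overline SZS$, which has length $O(Lm^2)$.

*No failure when $L=\mathrm{OPT}$.* Consider an open pair $(s,t)$ in iteration $j$, and let $Q$ be its path from $(\ast)$. It suffices to show that $Q$ meets $R$, because then both $s$ and $t$ are within distance $L$ of $R$ in $H^*$.

Suppose $Q$ misses $R$. Choose $a,b\in X_j$ with $a\to_S s$ and $b\to_S t$. The two walks witnessing this avoid $X_{j-1}$, since otherwise $s$ or $t$ would lie in $R$. The path $Q$ also avoids $X_{j-1}\subseteq R$. Thus $a$ and $b$ are joined in $G-X_{j-1}$ by a walk of length at most $2\sigma+L=d$. They therefore lie on the same deleted shortest path, at most $d$ apart. Hence
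$$s\to_{\overline S}a\to_Z b\to_S t,$$
contradicting that the pair is open. ∎

### 5.2 The rounding theorem of [5]

The *poise* of a tree is its maximum degree plus its diameter. The main technical step in [5] is its Theorem 1.4, which rounds a fractional solution to a tree of small poise. We did not need this result, but the procedure of Lemma 2 also proves it.

**Proposition 5** ([5]). *Let $r$ be a vertex, and let $T$ be a set of $k\ge2$ other vertices. Suppose that edge capacities $x\ge0$ sum to at most $\lambda$ at each vertex. Suppose also that each $t\in T$ can separately send a unit flow to $r$, within these capacities, on paths of average length at most $\lambda$. Then one can find in polynomial time a tree of poise $O(\lambda\log k)$ containing $T\cup\{r\}$.*

*Proof.* Clearly $\lambda\ge1$. We may assume $\lambda\le n$, since otherwise any tree containing $T\cup\{r\}$ will do. Run the procedure of Lemma 2 with $R=\{r\}$ and $L=\lceil2\lambda\rceil$.

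By Markov's inequality, at least half of each terminal's flow uses paths of length at most $L$. So, at every level of the recursion, the edges between a ball $B_t$ and $W$ have total capacity at least $1/2$. These edge sets are disjoint for different balls. Any $q$ balls therefore have at least $q/(2\lambda)\ge q/L$ neighbours in $W$. By Hall's theorem the required assignment exists, and the procedure does not fail.

The resulting schedule has length $O(\lambda\log k)$. The edges on which vertices first hear from $r$ form a tree whose depth and maximum degree are at most this length. ∎
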